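\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sol}{S^{\mathrm{sol}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\title{\bf Soliton resolution and long-time asymptotics for the Heisenberg ferromagnet equation with square-integrable initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior of the Heisenberg ferromagnet equation for initial data that differ from the ground state by a square-integrable function and satisfy one condition at infinite spectral parameter. The condition holds for all such data of finite energy, and for many of infinite energy, including step functions without antipodal jumps. Infinitely many eigenvalues, multiple eigenvalues and arbitrary spectral singularities are allowed. Using a Riemann-Hilbert problem in which the scattering coefficient $a(k)$ is never divided out of the unknown, we prove that the solution approaches an explicit reflectionless solution, uniformly on the line when the energy is finite. We also find the velocity distribution of the magnetization and the amplitude of the radiation. For every Schwartz datum we obtain the phase as well, with error $O(t^{-1}\log t)$, away from a compact null set of velocities and uniformly through $x/t=0$.
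\end{abstract}

\section{Introduction}

The Heisenberg ferromagnet (HF) equation $\mathbf s_t=\mathbf s\times\mathbf s_{xx}$, $|\mathbf s|=1$, governs long waves in an isotropic spin chain. It also governs the unit tangent of a vortex filament moving by its binormal \cite{Hasimoto}, and in that setting discontinuous data are natural, because they describe filaments with corners \cite{BV}. Takhtajan integrated the equation by the inverse scattering method \cite{Takhtajan}. Zakharov and Takhtajan showed that it is gauge equivalent to the focusing nonlinear Schr\"odinger (NLS) equation \cite{ZT}; see also \cite{FT}.

The long-time theory of the NLS equation began with Zakharov and Manakov \cite{ZM} and Its \cite{Its}. It was made rigorous by the nonlinear steepest descent method of Deift and Zhou \cite{DZ} and by its $\bar\partial$ version \cite{MM,DM}. Borghese, Jenkins and McLaughlin \cite{BJM} proved soliton resolution for focusing NLS data in $H^{1,1}$ with finitely many simple eigenvalues and no spectral singularities. These spectral hypotheses can fail in the Schwartz class \cite{Zhou}, and square-integrable solutions can be very different from solitons plus ordinary radiation \cite{BLM}. For the spin field itself, Li \cite{Li} proved modified scattering for small, smooth, localized data, and Desiraju, Its and Prokhorov \cite{DIP} studied the anisotropic equation by steepest descent on a torus. Zhou, Geng and Xue \cite{ZGX} considered the HF equation with Schwartz data for which $a(k)$ has no zeros. They stated a leading-order formula for the primitives of the potentials, with error $O(t^{-1}\log t)$ and a coefficient containing the factor $(x/t)^{-2}$. Soliton resolution has recently been proved for the Benjamin-Ono equation \cite{GGM} and the half-wave maps equation \cite{GL}. Both proofs rest on explicit solution formulas for those equations.

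We consider the Cauchy problem in the matrix form
\begin{equation}\label{HF}
S_t=\frac1{2i}[S,S_{xx}],\qquad S=\begin{pmatrix}w&u\\ \bar u&-w\end{pmatrix},\quad w^2+|u|^2=1,\qquad S(x,0)=S_0(x),
\end{equation}
so that $u_t=-i(u_xw-uw_x)_x$. The system printed in \cite{ZGX} has the coefficient $\frac12$ in place of $i$ and a second potential $v$. For $v\equiv0$ it is the backward heat equation, which cannot be solved for general Schwartz data. It becomes \eqref{HF} when $t$ is replaced by $2it$ and $v=\bar u$, and we compare with \cite{ZGX} in this sense. We do not use its formulas.

A measurable matrix function of the form in \eqref{HF} is called a spin field. We assume that the magnetization
\[
\cM=\int_\R(1-w_0)\dd x=\tfrac12\|S_0-\sigma_3\|_{L^2}^2
\]
is finite. We show in Section 2 that the reciprocal transmission coefficient then factorizes in the upper half-plane $\C_+$ as
\begin{equation}\label{afact}
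a(k)=e^{i\tau k}\prod_jB_j(k)\,\exp\Big(i\int_\R\frac{ks}{s-k}\dd\mu_c(s)\Big),\qquad B_j(k)=\frac{1-k/k_j}{1-k/\bar k_j}.
\end{equation}
Here $\tau\ge0$, the $k_j$ are the zeros of $a$ repeated by multiplicity, and $\mu_c$ is a finite positive measure on $\R\setminus\{0\}$. Put
\[
m_j=\frac{2\im k_j}{|k_j|^2},\qquad \mu=\mu_c+\sum_jm_j\delta_{\re k_j},\qquad \nu(s)=\frac1\pi\log\frac1{|a(s)|}.
\]
Then $\dd\mu=s^{-2}\nu(s)\dd s+\dd\mu_s$, where $\mu_s$ is singular.

We call $S_0$ \emph{admissible} if $\cM<\infty$ and $\tau=0$. By Lemma \ref{adm}, every spin field with $S_0-\sigma_3\in H^1$ (finite energy) is admissible. So is every spin field with $\cM<\infty$ that tends to $\sigma_3$ at infinity, has one-sided limits everywhere, and never jumps between antipodal points. For example, if $S_0$ is constant on $(0,1)$ and equals $\sigma_3$ elsewhere, then $a=\frac12(1+w_0)+\frac12(1-w_0)e^{2ik}$. This datum is admissible unless $w_0=-1$, and it has infinitely many eigenvalues if $-1<w_0<0$. The gauge transformation differentiates $S$, so such data lie outside the reach of the $L^2$ theory of the NLS equation. For admissible data, \emph{solution} means the $L^2$ limit of smooth solutions, which exists and is unique by Proposition \ref{flow}. For finite energy it is the usual weak solution obtained by smooth approximation.

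At a zero $\zeta$ of multiplicity $\ell$, the ratio of the two Jost solutions is a function $c_\zeta(k)$ defined modulo $(k-\zeta)^\ell$. For $\ell=1$ it is the norming constant. With the convention $\sgn0=0$, set
\begin{equation}\label{cplus}
c_\zeta^+(k)=c_\zeta(k)\exp\Big(i\int_\R\sgn(s-\re\zeta)\frac{ks}{s-k}\dd\mu_c(s)\Big).
\end{equation}
Let $\sol$ be the reflectionless solution with eigenvalues $k_j$ and norming data $c_\zeta^+$, constructed in Section 2.4. It equals $\sigma_3$ if $a$ has no zeros, a multi-soliton if it has finitely many, and a limit of multi-solitons otherwise.

Our contributions are the following. (1) We prove soliton resolution for all finite-energy data, with no weight and no spectral hypothesis, and for all admissible data of infinite energy. (2) We identify the limiting soliton parameters in every case, including the case in which an atom of $\mu_c$ travels with a soliton. (3) We find the radiation amplitude for the same data. (4) For Schwartz data we remove the assumption of \cite{ZGX} that $a$ has no zeros, estimate $u$ itself as well as its primitive, and cover the transition at $x/t=0$.

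\begin{theorem}\label{main}
Let $S$ be the solution of \eqref{HF} with an admissible datum $S_0$. The following hold as $t\to\infty$.
\begin{itemize}
\item[(i)] $\displaystyle\sup_{x\in\R}\|S(\cdot,t)-\sol(\cdot,t)\|_{L^2(x,x+1)}\to0$. If $S_0-\sigma_3\in H^1$, then
\[
\|S(\cdot,t)-\sol(\cdot,t)\|_{L^\infty(\R)}\to0 .
\]
\item[(ii)] $\mu(\R)=\cM$, and for every $\kappa\in\R$ with $\mu(\{\kappa\})=0$,
\[
\int_{-\infty}^{4\kappa t}\big(1-w(x,t)\big)\dd x\to\mu\big((-\infty,\kappa)\big).
\]
\item[(iii)] For every closed set $K\subset\R$ with $\mu_s(K)=0$,
\[
\int_K\Big(\sqrt{2t}\,|u(4\kappa t,t)|-\frac{\sqrt{\nu(\kappa)}}{|\kappa|}\Big)^2\dd\kappa\to0 .
\]
\end{itemize}
\end{theorem}

For Schwartz data, let $r$ be the reflection coefficient \eqref{rdef}, so that $r(0)=0$ and $\nu=\frac1{2\pi}\log(1+|r|^2)$. Let $Z$ be the set of real parts of the zeros of $a$ in $\overline{\C_+}$. It is compact and has measure zero.

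\begin{theorem}\label{schw}
Let $S_0-\sigma_3\in\mathscr S(\R)$, and let $K\subset\R\setminus Z$ be compact. As $t\to\infty$, uniformly for $k_0=x/(4t)\in K$,
\begin{align}
u(x,t)&=\frac{\mathcal A}{\sqrt t}\,e^{-ix^2/4t}+O\Big(\frac{\log t}t\Big),\label{uas}\\
\int_x^{\pm\infty}u(y,t)\dd y&=\frac{\mathcal A}{\sqrt t}\int_x^{\pm\infty}e^{-iy^2/4t}\dd y+O\Big(\frac{\log t}{\sqrt t+|x|}\Big),\qquad \pm x\ge0,\label{pas}
\end{align}
where $\nu=\nu(k_0)$,
\[
\mathcal A=\frac{r(k_0)}{k_0}\,\frac{\Gamma(1+i\nu)\,e^{-\pi\nu/2-i\pi/4}}{2\sqrt\pi}\,\delta_0^2\,(8t)^{-i\nu},
\]
and
\[
\delta_0=\lim_{\C_+\ni k\to k_0}(k-k_0)^{-i\nu}\delta(k),\qquad
\delta(k)=\prod_{\re k_j<k_0}B_j(k)\,\exp\Big(i\int_{-\infty}^{k_0}\frac{ks}{s-k}\dd\mu_c(s)\Big).
\]
At $k_0=0$ the quotient $r(k_0)/k_0$ means $r'(0)=i\int_\R u_0\dd x$.
\end{theorem}

Theorem \ref{main} gives no rate and does not determine the phase of the radiation. We do not treat data with $\tau>0$, and we obtain no pointwise radiation formula for $k_0\in Z$.

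Several ingredients come from earlier work. An entire transfer matrix was used to bypass spectral singularities by Zhou \cite{Zhou} and by Bilman and Miller \cite{BM}. The contractivity of the Jost solutions belongs to Potapov's theory of multiplicative integrals \cite{Potapov}. Classifying all limits of translates is in the spirit of Remling's theorem \cite{Remling}. The dressing method is that of \cite{ZS}, and the parabolic-cylinder model is that of \cite{Its,DZ}. The proof of Theorem \ref{schw} adapts the $\bar\partial$ method of \cite{MM,DM,BJM}. The principal new steps are Lemmas \ref{sep}, \ref{atom1} and \ref{atom2}.

Section 2 develops the spectral theory for square-integrable data, formulates the Riemann-Hilbert (RH) problem, and constructs $S$ and $\sol$. Section 3 classifies the limits of the Jost matrix along rays, compares them with the reflectionless solution, and then analyzes the radiation near the stationary point.

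\section{Spectral analysis and Riemann-Hilbert problem}

We use the following notation.
\begin{itemize}
\item $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, $e_1,e_2$ is the standard basis of $\C^2$, and $\dagger$ is the Hermitian conjugate. For a column $p$ we put $p^\perp=(p_2,-p_1)$.
\item $|\cdot|$ is the Euclidean norm of a vector or tensor, and the operator norm of a matrix. We write $A\lesssim B$ for $A\le CB$.
\item $\eta=\im k$, $\theta=kx-2k^2t$, $k_0=x/4t$ and $\theta_0=x^2/8t$. Thus
\begin{equation}\label{phase}
\theta=\theta_0-2t(k-k_0)^2,\qquad |e^{2i\theta}|=e^{-2\eta(x-4t\re k)} .
\end{equation}
\item Convergence in $k$ is locally uniform. We freely use the canonical factorization of bounded analytic functions and their quotients; see \cite[Ch.~1]{dB}.
\end{itemize}

\subsection{Lax pair and Jost solutions}

Equation \eqref{HF} is the compatibility condition of
\begin{equation}\label{Lax}
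\psi_x=-ikS\psi,\qquad \psi_t=(2ik^2S-kSS_x)\psi .
\end{equation}
Writing $\psi=Ne^{-i\theta\sigma_3}$ with $N=(f,g)$, the first equation becomes
\begin{equation}\label{ode}
f_x=ik(I-S)f,\qquad g_x=-ik(I+S)g .
\end{equation}
In this subsection and the next, $S$ is a spin field with finite magnetization $\cM$, and $m_-(x)=\int_{-\infty}^x(1-w)$, $m_+(x)=\int_x^\infty(1-w)$.

\begin{lemma}\label{jost}
For $k\in\C_+$, \eqref{ode} has unique solutions with $f\to e_1$ as $x\to-\infty$ and $g\to e_2$ as $x\to+\infty$. They are analytic in $k$, depend continuously on $S-\sigma_3\in L^2$, and satisfy $0<|f|,|g|\le1$ and
\begin{equation}\label{low}
\tfrac12|f-e_1|^2\le|1-f_1|\le\frac{|k|^2}\eta m_-(x),\qquad
\tfrac12|g-e_2|^2\le|1-g_2|\le\frac{|k|^2}\eta m_+(x).
\end{equation}
\end{lemma}

\begin{proof}
Since $I-S\ge0$, every solution of the first equation satisfies
\begin{equation}\label{mono}
(|f|^2)_x=-2\eta f^\dagger(I-S)f\le0 .
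\end{equation}
This gives uniqueness. Let $f^R$ be the solution with $f^R(-R)=e_1$. For $x\ge-R$, the Cauchy-Schwarz inequality for the form $I-S$ gives
\[
|1-f_1^R|^2=|k|^2\Big|\int_{-R}^xe_1^\dagger(I-S)f^R\Big|^2\le|k|^2m_-(x)\frac{1-|f^R|^2}{2\eta}\le\frac{|k|^2}\eta m_-(x)|1-f_1^R| .
\]
Also $|f^R-e_1|^2\le2\re(1-f_1^R)$, so $f^R$ satisfies \eqref{low}. By \eqref{mono}, for $R'>R$,
\[
|f^{R'}(x)-f^R(x)|^2\le|f^{R'}(-R)-e_1|^2\le2|k|^2m_-(-R)/\eta .
\]
Hence $f^R$ converges, uniformly along any $L^2$-convergent sequence of spin fields. This proves the claims for $f$. Those for $g$ follow on replacing $S(x)$ by $-\sigma_1S(-x)\sigma_1$.
\end{proof}

We call $N=(f,g)$ the Jost matrix. Its determinant $a(k)$ is independent of $x$, equals $\lim_{x\to+\infty}f_1$, and satisfies $|a|\le1$.

\subsection{Eigenfunctions near $k=0$ and $k=\infty$}

\begin{lemma}\label{trace}
The factorization \eqref{afact} holds, and $\cM=\tau+\mu(\R)$.
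\end{lemma}

\begin{proof}
Take $k=i\eta$. Integrating \eqref{ode} gives
\[
\frac{1-a(i\eta)}\eta=\int_\R(1-w)f_1\dd x-\int_\R uf_2\dd x .
\]
By \eqref{low}, $f\to e_1$ uniformly as $\eta\to0$. By \eqref{mono} and \eqref{low},
\[
\|(I-S)f\|_{L^2}^2=2\int f^\dagger(I-S)f\le2\cM .
\]
Therefore $2f_2=((I-S)f)_2+\bar uf_1+(1-w)f_2$ is bounded in $L^2$ and tends weakly to zero. It follows that $a(i\eta)=1-\cM\eta+o(\eta)$.

The canonical factorization gives
\[
\log\frac1{|a(k)|}=\tau\eta+\sum_j\log\frac1{|B_j(k)|}+\int\frac{\eta\dd\varsigma(s)}{|s-k|^2},
\]
with a positive measure $\varsigma$ whose absolutely continuous part is $\nu\dd s$. Put $k=i\eta$, divide by $\eta$ and let $\eta\to0$. Fatou's lemma shows that $\sum m_j$ and $\mu_c=s^{-2}\varsigma$ are finite. Moreover
\begin{equation}\label{Bj}
|1-B_j(k)|=\frac{m_j}{|1/k-1/\bar k_j|}\le\frac{|k|^2}\eta m_j .
\end{equation}
By dominated convergence, the right side of \eqref{afact} equals $1-(\tau+\mu(\R))\eta+o(\eta)$ at $k=i\eta$. It has the same modulus as $a$, so it equals $a$, and the lemma follows. (This is the angular derivative formula of \cite{AC}.)
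\end{proof}

Let $B=\prod B_j$. For a Borel set $E\subset\R$ put
\[
d_E(k)=\exp\Big(i\int_E\frac{ks}{s-k}\dd\mu_c(s)\Big),\qquad a_E=d_E\prod_{\re k_j\in E}B_j .
\]
The same computation gives
\begin{equation}\label{aE}
a_E(i\eta)=1-\mu(E)\eta+o(\eta),\qquad\eta\to0 .
\end{equation}
We also have
\begin{equation}\label{line}
\int_{-R}^R\log\frac1{|a(s+i\eta)|}\dd s\le C_R\cM,\qquad0<\eta\le R .
\end{equation}
Indeed, a zero with $|k_j|\le4R$ contributes at most $2\pi\im k_j=\pi|k_j|^2m_j$ to the integral. A zero with $|k_j|>4R$ contributes at most $2\eta\im k_j/|k-k_j|^2\le4\eta m_j$ to the integrand. The measure $\mu_c$ is split in the same way.

\begin{lemma}\label{adm}
Suppose that $S$ has one-sided limits everywhere, tends to $\sigma_3$ at $\pm\infty$, and $S(x+)\ne-S(x-)$ for all $x$. Then $\tau=0$. If $S-\sigma_3\in H^1$, then in addition $\sum\im k_j<\infty$.
\end{lemma}

\begin{proof}
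Take $k=i\eta$. Define unit vectors $\mathbf s$ and $\mathbf n$ by $S=\sum s_j\sigma_j$ and $n_j=f^\dagger\sigma_jf/|f|^2$. From \eqref{ode},
\[
(\log|f|)_x=-\tfrac\eta2|\mathbf s-\mathbf n|^2,\qquad\mathbf n_x=2\eta\big(\mathbf s-(\mathbf s\cdot\mathbf n)\mathbf n\big).
\]
The second relation is the bicycle equation; see \cite{BLPT}. The function $f_2$ is Lipschitz and square integrable, so it vanishes at $+\infty$. Hence
\begin{equation}\label{bike}
\log\frac1{|a(i\eta)|}=\frac\eta2\|\mathbf s-\mathbf n\|_{L^2}^2 .
\end{equation}

Only finitely many jumps of $\mathbf s$ exceed a given size, so all jump angles are at most $\pi-2\epsilon_0$ for some $\epsilon_0>0$. Given $\epsilon\ll\epsilon_0$, divide $\R$ into finitely many intervals on each of which $|\mathbf s-\mathbf p|\le\epsilon$ for a constant unit vector $\mathbf p$. On the two unbounded intervals take $\mathbf p=(0,0,1)$. The angle $\varphi$ between $\mathbf n$ and $\mathbf p$ satisfies $\varphi_x\le-2\eta(\sin\varphi-\epsilon)$, and $\varphi(-\infty)=0$. By induction over the intervals, for large $\eta$ we have $\varphi\le2\epsilon$ except in an initial layer of length $O(1/\eta)$ in each interval. Thus $\mathbf n\to\mathbf s$ almost everywhere as $\eta\to\infty$, and uniformly if $\mathbf s$ is continuous. Also $n_3\ge\frac12$ outside a fixed bounded interval.

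Integrating $(n_3)_x\ge2\eta[(1-\mathbf s\cdot\mathbf n)n_3-(1-w)]$ over the tails gives, for large $R$,
\[
\int_{|x|>R}(1-\mathbf s\cdot\mathbf n)\le2\int_{|x|>R}(1-w)+\frac1\eta .
\]
So $\|\mathbf s-\mathbf n\|_{L^2}\to0$, and $\tau=0$ by \eqref{bike}.

If $S-\sigma_3\in H^1$, then $\mathbf s\cdot\mathbf n\ge0$ for large $\eta$, and $q=|\mathbf s-\mathbf n|$ satisfies $(q^2/2)_x\le|\mathbf s_x|q-\eta q^2$. Hence $\|q\|_{L^2}\le\|\mathbf s_x\|_{L^2}/\eta$, and $\eta\log|a(i\eta)|$ is bounded. Since $-\eta\log|B_j(i\eta)|\to2\im k_j$, Fatou's lemma finishes the proof.
\end{proof}

\subsection{Riemann-Hilbert problem}

From now on $S_0$ is admissible, and $N_0=(f_0,g_0)$ is its Jost matrix at $x=0$. We formulate the RH problem at a point $(x,t)$, $t\ge0$, as follows.

\medskip
\noindent\emph{Find $N=(f,g)$, analytic in $\C_+$ with $|f|,|g|\le1$, such that
\begin{equation}\label{RH}
T=Ne^{-i\theta\sigma_3}N_0^{-1}
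\end{equation}
extends to an entire function of $k$ with $T(\R)\subset SU(2)$ and $T(0)=I$.}
\medskip

\noindent The usual jump relation is contained in the unitarity of $T$ on $\R$. Any solution satisfies $\det N=a$, $|T(\bar k)|=|T(k)|$ and
\begin{equation}\label{aT}
aT=e^{-i\theta}fg_0^\perp-e^{i\theta}gf_0^\perp .
\end{equation}

The Jost matrix $N_y=(f_y,g_y)$ of $S_0$ at a point $y$ solves the problem at $(y,0)$. The corresponding $T_y$ is the transfer matrix of $\psi_x=-ikS_0\psi$ from $0$ to $y$. (Here the subscript $y$ is a label.) In particular $|f_y|=|f_0|$ almost everywhere on $\R$, so $|f_y(k)|$ is at most the Poisson integral of $|f_0|$. Letting $y\to-\infty$, and arguing likewise for $g$, we find $|f_0|=|g_0|=1$ almost everywhere on $\R$. There we define
\begin{equation}\label{rdef}
b=f_0^\dagger g_0,\qquad r=b/a,\qquad\text{so that}\quad|a|^2+|b|^2=1 .
\end{equation}

If $S_0-\sigma_3$ is Schwartz, then \eqref{HF} has a unique global smooth solution, which stays in this class and conserves $\|S_x\|_{L^2}$ \cite{ZGT,CSU,FT}. Let $T(x,t,k)$ solve \eqref{Lax} with $T(0,0,k)=I$. The vector $e^{i\theta}Tf_0$ solves the first equation of \eqref{ode}. It tends to $e_1$ as $x\to-\infty$ when $t=0$. It does so for every $t$, because the coefficient in the time equation tends to $2ik^2\sigma_3$ locally uniformly in $t$. The same applies to $e^{-i\theta}Tg_0$. Thus the Jost matrix of a Schwartz solution solves the RH problem.

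\begin{lemma}\label{RHlem}
The RH problem has at most one solution. For $\kappa\in\R$ and $\varrho>0$,
\begin{equation}\label{Tbound}
\max_{|k-\kappa|\le\varrho}\log|T|\le\log2+\max_{|k-\kappa|\le2\varrho}|\im\theta|+\frac1{\varrho^2}\iint_{\substack{|k-\kappa|<2\varrho\\ \eta>0}}\log\frac1{|a|},
\end{equation}
and the last term is at most $2C_R\cM/\varrho$ when $|\kappa|+2\varrho\le R$.
\end{lemma}

\begin{proof}
By \eqref{aT}, $\log|T|\le\log2+|\im\theta|-\log|a|$ in $\C_+$. The sub-mean value inequality and \eqref{line} give the bounds.

For two solutions, $E=T\tilde T^{-1}=N\tilde N^{-1}$ is entire and unitary on $\R$, and $aE$ is bounded in $\C_+$. Each entry of $E$ is therefore a quotient of bounded analytic functions. Its canonical factorization has no singular measure, because it is analytic across $\R$. It has no growing exponential factor, because $\tau=0$. So $E$ is bounded in $\C_+$, and by symmetry in $\C$. Thus $E=E(0)=I$.
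\end{proof}

\begin{lemma}\label{cpt}
Let $S_n$ be spin fields, and let $N_n(x,k)$ solve \eqref{ode} with $S=S_n$. Assume that $N_n$ is analytic in $\C_+$ with columns of norm at most $1$, and that $\det N_n$ converges to $a$ or to $B$. Then along a subsequence $S_n\to S_*$ in $L^2_{\rm loc}$ and $N_n\to N_*$ locally uniformly, where $S_*$ is a spin field and $N_*$ solves \eqref{ode} with $S=S_*$.
\end{lemma}

\begin{proof}
Choose a subsequence with $S_n\to S_*$ weak-$*$ in $L^\infty$ and, by the Montel and Arzel\`a-Ascoli theorems, $N_n\to N_*$. The integrated form of \eqref{ode} passes to the limit, and $|S_*|\le1$. For any bounded interval $J$, the identity in \eqref{mono} gives
\[
|\det N_*(i\eta)|\le\exp\Big(-\eta\int_J(1-|S_*|)\dd x\Big).
\]
Neither $a$ nor $B$ has an exponential factor, so $|S_*|=1$ almost everywhere. Weak convergence of unit vectors to unit vectors is strong in $L^2_{\rm loc}$.
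\end{proof}

The next lemma separates the spectrum according to velocity. It takes the place of contour deformation.

\begin{lemma}\label{sep}
Let $N_n$ solve the RH problem at $(x_n,t_n)$, let $N_n\to(\phi_-,\phi_+)$, and let $\kappa\in\R$. If $x_n-4\kappa t_n\to+\infty$, then $|\phi_-|\le|a_{(-\infty,\kappa)}|$. If $x_n-4\kappa t_n\to-\infty$, then $|\phi_+|\le|a_{(\kappa,\infty)}|$.
\end{lemma}

\begin{proof}
Consider the first case. Fix $y\in\R$ and put $\vartheta_n=\theta(x_n,t_n,k)-ky$. The function $F_n=e^{i\vartheta_n}T_nT_y^{-1}$ is entire, $|F_n|=1$ on $\R$, and
\[
aF_n=f_ng_y^\perp-e^{2i\vartheta_n}g_nf_y^\perp .
\]
By \eqref{phase}, in the quadrant $\re k<\kappa$, $\eta>0$ we have $|aF_n|\le2$ for large $n$, and $aF_n\to\phi_-g_y^\perp$.

Take a rectangle $\mathcal R=(s_1,s_2)\times(0,H)$ with $s_2<\kappa$, such that $|a|\ge c>0$ on its top and its two vertical sides. Almost all $s_1,s_2,H$ have this property, since $a$ has countably many zeros and nonzero vertical limits almost everywhere. Let $h$ be the harmonic measure of these three sides. The maximum principle gives $|F_n|\le(2/c)^h$ in $\mathcal R$. Hence $F=\phi_-g_y^\perp/a$ is analytic in $\mathcal R$ and obeys the same bound.

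Choose $s_1<s_1'<s_2'<s_2$ and $H'<H$. Let $\tilde a$ be the product of $d_{[s_1',s_2']}$ and of those $B_j$ with $k_j\in[s_1',s_2']\times(0,H']$. Then $|\tilde a|$ is bounded below on $\C_+\setminus\mathcal R$ and equals $1$ on $\R\setminus[s_1',s_2']$. In $\mathcal R$ we have $\phi_-g_y^\perp/\tilde a=F\,a/\tilde a$, and $|a/\tilde a|\le1$. So $\phi_-g_y^\perp/\tilde a$ is bounded and analytic in $\C_+$, with boundary values of norm at most $1$. Therefore $|\phi_-||g_y|\le|\tilde a|$.

Now let $y\to+\infty$, so that $|g_y|\to1$, and let the smaller rectangle exhaust the quadrant. This proves the first claim. For the second, use $e^{-i\vartheta_n}T_nT_y^{-1}$ in the quadrant $\re k>\kappa$ and let $y\to-\infty$.
\end{proof}

We can now define the solution. Spin fields with $S-\sigma_3\in C_c^\infty$ are dense in the $L^2$ class, as one sees by smoothing step functions. They are dense in the $H^1$ class, by mollifying, cutting off and normalizing.

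\begin{proposition}\label{flow}
Let $S^n$ be Schwartz solutions with $\|S^n(\cdot,0)-S_0\|_{L^2}\to0$. For each $t\ge0$, $S^n(\cdot,t)-\sigma_3$ converges in $L^2$. The limit defines a spin field $S(\cdot,t)$ that is independent of the sequence. Its magnetization is $\cM$, and its Jost matrix $N(x,t,k)$ solves the RH problem. If $S_0-\sigma_3\in H^1$, then $\|S_x(\cdot,t)\|_{L^2}\le\|S_{0,x}\|_{L^2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{jost}, the initial Jost matrices converge and $a_n\to a$. By Lemma \ref{trace}, the magnetization $\cM_n$ of $S^n$ is conserved, and $\cM_n\to\cM$. Fix $t$. Lemma \ref{cpt} gives a subsequence with $S^n(\cdot,t)\to S$ in $L^2_{\rm loc}$ and $N^n\to N$. By \eqref{Tbound} the entire functions $T^n$ are locally bounded, so they converge as well. Hence $N$ solves the RH problem. By uniqueness, $N$ does not depend on the sequence, and by \eqref{ode} neither does $S$.

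Apply Lemma \ref{sep} to $N$, with $t$ fixed, $x\to+\infty$ and $\kappa$ arbitrary. Since $\tau=0$, it gives $\limsup_{x\to+\infty}|f(x,t,k)|\le|a(k)|$. By \eqref{low}, $m_-^n(x)\ge(1-|f^n(x,t,i\eta)|)/\eta$. Therefore
\[
\limsup_{x\to+\infty}\,\limsup_{n\to\infty}m_+^n(x)\le\cM-\frac{1-|a(i\eta)|}\eta ,
\]
and the right side tends to $0$ with $\eta$. The same holds at $-\infty$. So the convergence holds in $L^2(\R)$, and $N$ is the Jost matrix of $S$. The last claim follows by approximating $S_0$ in $H^1$.
\end{proof}

\subsection{The reflectionless solution}

Let $\zeta$ be a zero of $a$ of multiplicity $\ell$. Since $f_0(\zeta)$ and $g_0(\zeta)$ are nonzero, we have $f_0\equiv c_\zeta g_0$ modulo $(k-\zeta)^\ell$, with $c_\zeta(\zeta)\neq0$. By \eqref{RH},
\begin{equation}\label{null}
N(x,t,k)\begin{pmatrix}1\\-c_\zeta e^{2i\theta}\end{pmatrix}\equiv0\pmod{(k-\zeta)^\ell}.
\end{equation}
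Put $p_\zeta=(1,-c_\zeta^+e^{2i\theta})^T$, with $c_\zeta^+$ as in \eqref{cplus}. Following the dressing method \cite{ZS}, define
\[
\Phi_0=I,\qquad\Phi_j=\big(I+(B_j-1)\Pi_j\big)\Phi_{j-1},
\]
where $\Pi_j(x,t)$ is the orthogonal projection onto the first nonzero Taylor coefficient of $\Phi_{j-1}p_{k_j}$ at $k_j$. Suppose that $k_j$ occurs $l$ times among $k_1,\dots,k_{j-1}$. By induction $\Phi_{j-1}p_{k_j}$ vanishes to order at least $l$. Multiplying by $\adj\Phi_{j-1}$ shows that the order is exactly $l$. So $\Pi_j$ is smooth in $(x,t)$, and $\Phi_jp_{k_j}$ vanishes to order $l+1$.

Let $\psi=\Phi_je^{-i\theta\sigma_3}$, and let $\zeta$ occur $l$ times among $k_1,\dots,k_j$. Near $\zeta$,
\[
\psi\begin{pmatrix}1&0\\-c_\zeta^+&1\end{pmatrix}=H\diag\big((k-\zeta)^l,1\big)
\]
with $H$ analytic and invertible. Hence $\psi_x\psi^{-1}$ and $\psi_t\psi^{-1}$ have no pole at $\zeta$. They have none at $\bar\zeta$, because $\psi(\bar k)^\dagger\psi(k)=I$. So they are polynomials in $k$, and they vanish at $k=0$. Write $\Phi_j\sigma_3\Phi_j^{-1}=S_j+G/k+O(k^{-2})$ at infinity. Then $S_j$ is a spin field, $S_jG+GS_j=0$, and
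\[
\psi_x\psi^{-1}=-ikS_j,\qquad\psi_t\psi^{-1}=2ik^2S_j+2ikG .
\]
Compatibility gives $2iG=-S_jS_{j,x}$. Thus $S_j$ solves \eqref{HF}; it is the $j$-soliton solution. Since $|B_l(k)-B_l(\infty)|\sim2\im k_l/|k|$ at infinity,
\begin{equation}\label{Lip}
|S_{j,x}|=2|G|\le8\sum_{l\le j}\im k_l .
\end{equation}

By \eqref{Bj}, $\Phi_j$ converges to a limit $\Phi$, uniformly in $(x,t)$, and
\begin{equation}\label{Phi}
|\Phi|\le1,\qquad\det\Phi=B,\qquad|\Phi-I|\le\cM|k|^2/\eta,\qquad\Phi p_\zeta\equiv0\pmod{(k-\zeta)^\ell}.
\end{equation}
By Lemma \ref{cpt}, $S_j(\cdot,t)$ converges in $L^2_{\rm loc}$ to the spin field for which $\Phi$ solves \eqref{ode}. This spin field is $\sol(\cdot,t)$.

\section{Long-time asymptotics}

\subsection{Limits along a ray}

Throughout this subsection,
\begin{equation}\label{seq}
t_n\to\infty,\qquad\frac{x_n}{4t_n}\to\kappa\in[-\infty,\infty],\qquad N(x_n,t_n,\cdot)\to(\phi_-,\phi_+).
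\end{equation}
Lemma \ref{sep}, applied to points on either side of $\kappa$, gives
\begin{equation}\label{div}
|\phi_-|\le|a_{(-\infty,\kappa)}|,\qquad|\phi_+|\le|a_{(\kappa,\infty)}| .
\end{equation}
This accounts for all of $a$ except the factor $a_{\{\kappa\}}$. The eigenvalues in that factor produce solitons. We must show that an atom of $\mu_c$ at $\kappa$ produces no localized wave, and find how it is shared between the two columns.

Suppose that $\kappa$ is finite and $\omega=\kappa^2\mu_c(\{\kappa\})>0$. In the variable $\lambda=1/(\kappa-k)\in\C_+$ we have $d_{\{\kappa\}}=e^{i\omega(\lambda-1/\kappa)}$. For a tensor-valued function $F$ that is bounded and analytic in a half-plane $\im\lambda>c$, let
\[
\ord F=-\limsup_{y\to+\infty}y^{-1}\log|F|_{\lambda=iy}.
\]
This is the smallest exponent among the exponential factors of the components of $F$. The canonical factorization gives
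\begin{equation}\label{ord}
|F|\le e^{-(\im\lambda-c)\ord F}\sup|F|,\qquad\ord(F\otimes G)=\ord F+\ord G,\qquad\ord a=\omega .
\end{equation}
If $\ord F\ne\ord G$, then $\ord(F+G)$ is the smaller of the two.

Multiplication by an invertible entire matrix function of $k$ does not change the order. So $|f_y|\le e^{-\im\lambda\ord f_0}$ for every $y$. Letting $y\to-\infty$ gives $\ord f_0=0$, and similarly $\ord g_0=0$. At the point $(x_n,t_n)$ put
\[
X=fg_0^\perp,\qquad Y=gf_0^\perp,\qquad\hat X=e^{-i\theta}X,\qquad\hat Y=e^{i\theta}Y .
\]
Then $|X|,|Y|\le1$, and $\hat X-\hat Y=aT$ by \eqref{aT}. The limits $X_*,Y_*$ satisfy $\ord X_*=\ord\phi_-$ and $\ord Y_*=\ord\phi_+$.

\begin{lemma}\label{atom1}
$\ord\phi_-+\ord\phi_+=\omega$.
\end{lemma}

\begin{proof}
The inequality $\le$ follows from $|a|\le|\phi_-||\phi_+|$. For the converse, let a prime denote $\partial_k$, and compute $G_n=\hat X'\otimes\hat Y-\hat Y'\otimes\hat X$ in two ways:
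\begin{align*}
G_n&=X'\otimes Y-Y'\otimes X-i\theta'(X\otimes Y+Y\otimes X)\\
&=(aT)'\otimes\hat Y-\hat Y'\otimes aT .
\end{align*}
The half-plane $\im\lambda>1$ is a bounded disc in the $k$-plane, and $\partial_k=\lambda^2\partial_\lambda$. In it, Cauchy's estimate gives $|X'|,|Y'|\le|\lambda|^2$ and $|a'|\lesssim|\lambda|^2e^{-\omega\im\lambda}$. The first expression shows that $\lambda^{-2}G_n/t_n$ is bounded there, uniformly in $n$. The second shows that its order is at least $\omega$, since $T$ and $\theta$ are entire. By \eqref{ord},
\[
|\lambda^{-2}G_n/t_n|\le Ce^{-\omega\im\lambda}
\]
with $C$ independent of $n$. Now $\theta'/t_n\to4(\kappa-k)=4/\lambda$. In the limit,
\[
|X_*\otimes Y_*+Y_*\otimes X_*|\lesssim|\lambda|^3e^{-\omega\im\lambda}.
\]
The left side is at least $\sqrt2|X_*||Y_*|$. Hence $\ord X_*+\ord Y_*\ge\omega$.
\end{proof}

\begin{lemma}\label{atom2}
If $|x_n-4\kappa t_n|\le\sqrt{t_n}$, then $\ord\phi_-=\ord\phi_+$.
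\end{lemma}

\begin{proof}
Write $t=t_n$ and $k_0=x_n/4t_n$. Define the reflection $F^\#(k)=\overline{F(2k_0-\bar k)}$, entry by entry. By \eqref{phase}, $(e^{\pm i\theta})^\#=e^{\mp i\theta}$. The oscillating factors therefore cancel in
\[
H_n=X\otimes X^\#-Y\otimes Y^\#=aT\otimes\hat X^\#+\hat Y\otimes(aT)^\# ,
\]
and $|H_n|\le2$ in $\C_+$. By \eqref{Tbound} with $\varrho=t^{-1/3}$, both $\log|T|$ and $|\im\theta|$ are $O(t^{1/3})$ for $|k-\kappa|\le t^{-1/3}$.

Let $L=t^{2/5}$, and consider the segment $\im\lambda=L$, $|\re\lambda|\le t^{9/20}$. On it, $t^{-1/2}\ll|k-\kappa|\le t^{-2/5}$. Since $|k_0-\kappa|\le t^{-1/2}$, we have there
\[
|a|\le e^{-\omega L},\qquad|a^\#|\le\exp\Big(-\frac{\omega\eta}{|k-(2k_0-\kappa)|^2}\Big)=e^{-(\omega+o(1))L}.
\]
As $t^{1/3}=o(L)$, it follows that $\log|H_n|\le-(\omega-o(1))L$ on the segment. Its length is much larger than $L$. So its harmonic measure in the strip $0<\im\lambda<L$, seen from a fixed point $\lambda$, is $(1-o(1))\im\lambda/L$. The two-constants theorem gives, in the limit,
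\[
|X_*\otimes X_*^\#-Y_*\otimes Y_*^\#|\le2e^{-\omega\im\lambda}.
\]
The reflection is now about $\kappa$, and it preserves the order. The two terms have orders $2\ord\phi_-$ and $2\ord\phi_+$, whose sum is $2\omega$. If these were unequal, the difference would have order less than $\omega$, a contradiction.
\end{proof}

\begin{proposition}\label{limit}
Under \eqref{seq}, $(\phi_-,\phi_+)=\Phi_*D$, where
\[
D=\diag\big(d_{(-\infty,\kappa)}d_{\{\kappa\}}^{\gamma},\ d_{(\kappa,\infty)}d_{\{\kappa\}}^{1-\gamma}\big),\qquad0\le\gamma\le1,
\]
and $\Phi_*$ is analytic in $\C_+$ with $|\Phi_*|\le1$, $\det\Phi_*=B$ and $\Phi_*(i\eta)\to I$ as $\eta\to0$. If $|x_n-4\kappa t_n|\le\sqrt{t_n}$, then $\gamma=\frac12$.
\end{proposition}

\begin{proof}
Put $\gamma=\frac12$ if there is no atom at $\kappa$, and $\gamma=\ord\phi_-/\omega$ otherwise. By \eqref{div}, \eqref{ord} and Lemma \ref{atom1}, the columns of $\Phi_*=(\phi_-,\phi_+)D^{-1}$ have norm at most $1$. Also $\det\Phi_*=B$, which has modulus $1$ almost everywhere on $\R$. So the boundary values of $\Phi_*$ are unitary, and $|\Phi_*|\le1$. The limit at $0$ follows from \eqref{low}, because $m_\pm\le\cM$. The last claim is Lemma \ref{atom2}.
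\end{proof}

\subsection{Comparison with the reflectionless solution}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Take any sequences $t_n\to\infty$ and $x_n\in\R$. By Lemma \ref{cpt} we may assume that $x_n/4t_n\to\kappa$ and
\begin{align*}
S(x_n+\cdot,t_n)&\to S_*,&N(x_n+y,t_n)&\to N_*(y),\\
\sol(x_n+\cdot,t_n)&\to\tilde S,&\Phi(x_n+y,t_n)&\to\tilde\Phi(y).
\end{align*}
It suffices to show that $S_*=\tilde S$. By Proposition \ref{limit}, $N_*(y)=\Phi_*(y)D$. The matrix $D$ does not depend on $y$, since the columns at different $y$ differ by invertible entire factors and so have the same order. We show that $\Phi_*(y)=\tilde\Phi(y)$. Then \eqref{ode} gives $S_*=\tilde S$.

Fix $y$ and a zero $\zeta$ of multiplicity $\ell$. Let $\mathcal O=\C[k]/(k-\zeta)^\ell$. We claim that $\Phi_*$ and $\tilde\Phi$ annihilate a common $\ell$-dimensional subspace $V$ of $\mathcal O^2$. Put $\Delta_n=x_n+y-4t_n\re\zeta$. After passing to a subsequence, there are three cases.

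If $\Delta_n>\sqrt{t_n}$, then $e^{2i\theta}$ and all its derivatives at $\zeta$ tend to $0$, by \eqref{phase}. By \eqref{null} and \eqref{Phi}, we can take $V=\mathcal Oe_1$. If $\Delta_n<-\sqrt{t_n}$, we take $V=\mathcal Oe_2$ in the same way.

If $|\Delta_n|\le\sqrt{t_n}$, then $\kappa=\re\zeta$ and $\gamma=\frac12$. So $D_{22}/D_{11}=c_\zeta^+/c_\zeta$ by \eqref{cplus}. By \eqref{null}, $N(x_n+y,t_n)D^{-1}$ annihilates the $\ell$-dimensional subspace $V_n=\mathcal Op_\zeta(x_n+y,t_n)$. By \eqref{Phi}, so does $\Phi(x_n+y,t_n)$. We take for $V$ a limit point of $V_n$ in the Grassmannian. This proves the claim.

The determinant of $\tilde\Phi$ vanishes at $\zeta$ to order exactly $\ell$. By the Smith normal form, the kernel of $\tilde\Phi$ on $\mathcal O^2$ has dimension $\ell$, and so it equals $V$. This kernel contains the columns of $\adj\tilde\Phi$. Hence $\Phi_*\adj\tilde\Phi$ is divisible by $B$, and $E=\Phi_*\tilde\Phi^{-1}$ is analytic in $\C_+$ with $|E|\le1$ and $\det E=1$. Such a matrix is unitary at every point. An analytic unitary matrix is constant, and $E(i\eta)\to I$ as $\eta\to0$. Thus $\Phi_*=\tilde\Phi$.

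If $S_0-\sigma_3\in H^1$, then $S(\cdot,t)$ is H\"older continuous uniformly in $t$, by Proposition \ref{flow}. Also $\sol(\cdot,t)$ is Lipschitz uniformly in $t$, by \eqref{Lip} and Lemma \ref{adm}. So the convergence is uniform.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Lemma \ref{trace} gives $\mu(\R)=\cM$. By \eqref{low} and \eqref{div},
\[
\liminf_{t\to\infty}m_-(4\kappa t,t)\ge\frac{1-|a_{(-\infty,\kappa)}(i\eta)|}\eta .
\]
By \eqref{aE}, the right side tends to $\mu((-\infty,\kappa))$ as $\eta\to0$. Likewise $\liminf m_+(4\kappa t,t)\ge\mu((\kappa,\infty))$. These two lower bounds add up to $\cM=m_-+m_+$, so both are limits.
\end{proof}

\subsection{Solving the model problem}

For $\rho\in\C$ put
\begin{equation}\label{beta}
\nu=\frac1{2\pi}\log(1+|\rho|^2),\qquad\beta=\frac{\rho\,\Gamma(1+i\nu)\,e^{i\pi/4-\pi\nu/2}}{\sqrt{2\pi}},
\end{equation}
so that $|\beta|^2=\nu$. With $z_1=e^{-i\pi/4}z$ and $z_2=e^{-3i\pi/4}z$, define the entire matrix
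\[
\Psi(z)=\begin{pmatrix}e^{-\pi\nu/4}D_{i\nu}(z_1)&\beta e^{(3\pi\nu-i\pi)/4}D_{-i\nu-1}(z_2)\\[2pt]
\bar\beta e^{(i\pi-\pi\nu)/4}D_{i\nu-1}(z_1)&e^{3\pi\nu/4}D_{-i\nu}(z_2)\end{pmatrix},
\]
where $D_p$ is the parabolic-cylinder function. Weber's equation and the relation $D_p'(\zeta)+\frac\zeta2D_p(\zeta)=pD_{p-1}(\zeta)$ give
\begin{equation}\label{model}
\Psi'=\begin{pmatrix}iz/2&\beta\\-\bar\beta&-iz/2\end{pmatrix}\Psi .
\end{equation}
By \cite[\S16.5]{WW}, $D_p(\zeta)=\zeta^pe^{-\zeta^2/4}(1+O(\zeta^{-2}))$ for $|\arg\zeta|\le\pi/2$. For $\pi/2\le\pm\arg\zeta\le\pi$ one must add
\[
-\frac{\sqrt{2\pi}}{\Gamma(-p)}e^{\pm i\pi p}\zeta^{-p-1}e^{\zeta^2/4}\big(1+O(\zeta^{-2})\big).
\]
These expansions are uniform for $p$ in compact sets. They show that $\det\Psi=1$ and that $\Psi e^{-iz^2\sigma_3/4}$ is bounded in $\overline{\C_+}$.

Fix a small $\epsilon>0$. Let $\chi$ be a smooth function of $\arg z$ that equals $0$ for $|\re z|\le\epsilon|z|$ and $1$ for $|\re z|\ge2\epsilon|z|$. In $\overline{\C_+}\setminus\{0\}$ put
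\[
P=\Psi L^0e^{-iz^2\sigma_3/4}z^{-i\nu\sigma_3},\qquad
L^0=\begin{pmatrix}1&-\chi\rho\\0&1\end{pmatrix}\ (\re z\ge0),\quad
L^0=\begin{pmatrix}1&0\\-\frac{\chi\bar\rho}{1+|\rho|^2}&1\end{pmatrix}\ (\re z\le0).
\]
The factor $L^0$ cancels the additional terms in the expansions above. Hence $P$ is bounded, and
\begin{equation}\label{Pinf}
P=I+\frac iz\begin{pmatrix}0&\beta\\\bar\beta&0\end{pmatrix}+O(z^{-2}),\qquad z\to\infty .
\end{equation}
The off-diagonal entries of $P$ are $O(|\beta|)$, uniformly in $z$ and for bounded $\rho$. By \eqref{model}, $\Psi^\dagger\Psi$ is constant on $\R$. Letting $z\to\pm\infty$, we find that for real $z$
\begin{equation}\label{gram}
\Psi^\dagger\Psi=\begin{pmatrix}1&\rho\\\bar\rho&1+|\rho|^2\end{pmatrix},\qquad P\in SU(2).
\end{equation}

Finally, for real $z\ne0$ and bounded $\nu$,
\begin{equation}\label{Psmall}
P_{11}=1+O(\nu z^{-2}),\qquad\frac{P_{12}}\beta=\mathcal F(z)+O(\nu z^{-2}),\qquad\mathcal F(z)=-e^{iz^2/2}\int_z^{\sgn(z)\infty}e^{-is^2/2}\dd s .
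\end{equation}
Indeed, $P_{11}$ and $P_{12}/\beta$ depend only on $z$ and $\nu$, and are entire in $\nu$. At $\nu=0$ they equal $1$ and $\mathcal F$, by \eqref{model} and \eqref{Pinf}. The differences, multiplied by $z^2$, are bounded uniformly in $z$ for $\nu$ in compact subsets of $|\im\nu|<1$. Cauchy's estimate in $\nu$ gives \eqref{Psmall}.

\subsection{Scaling near the stationary point}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Put $\alpha(\kappa)=\sqrt{\nu(\kappa)}/|\kappa|$, which belongs to $L^2(\R)$. Use the variables
\[
x=4\kappa t+\sqrt{2t}\,\xi,\qquad k=\kappa+\frac z{\sqrt{8t}},\qquad0\le\xi\le1,
\]
in which $\theta=\theta_0-(z-\xi)^2/4$. Define
\[
A_t(\kappa,\xi)=\sqrt{2t}\,e^{2i\theta_0}u(x,t),\qquad\mathcal E_t(\kappa)=\int_0^14t\big(1-w(x,t)\big)\dd\xi\ \ge\int_0^1|A_t|^2\dd\xi .
\]
Let $\kappa\ne0$ be a point at which $N_0$ has a nontangential limit with unit columns and $a(\kappa)\ne0$. Almost every point is of this kind. We claim that along any sequence $t\to\infty$ on which $\mathcal E_t(\kappa)$ is bounded,
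\begin{equation}\label{claim}
\Big|\int_0^1A_t(\kappa,\xi)\dd\xi\Big|\to\alpha(\kappa).
\end{equation}

The function $h=-\log|a|$ is nonnegative and superharmonic, so
\[
\frac1{2\pi\varrho}\int_{-\varrho}^\varrho h(\kappa+s+i\eta)\dd s\le h\big(\kappa+i(\varrho+\eta)\big).
\]
The right side stays bounded for small $\varrho$ and $\eta$. Hence the last term of \eqref{Tbound} is bounded as $\varrho\to0$. It follows that $\Xi_t(\xi,z)=e^{i\theta_0\sigma_3}T(x,t,k)$ is locally bounded in $z\in\C$, uniformly in $\xi$ and large $t$. It satisfies
\[
\partial_\xi\Xi_t=\Big[-\frac i2(z-\xi)\sigma_3+ik\sqrt{2t}(1-w)\sigma_3-ik\begin{pmatrix}0&A_t\\\bar A_t&0\end{pmatrix}\Big]\Xi_t .
\]
The middle term tends to $0$ in $L^1(0,1)$. Along a subsequence, $A_t\rightharpoonup A_*$ in $L^2(0,1)$ and $\Xi_t\to\Xi_*$ locally uniformly, and the equation passes to the limit.

Let $C=(f_0,g_0/a)(\kappa)$, and take $\rho=r(\kappa)$ in the model. By \eqref{RH}, $\Xi_*Ce^{-i(z-\xi)^2\sigma_3/4}$ is bounded in $\C_+$. By \eqref{rdef}, $C^\dagger C$ is the matrix in \eqref{gram}. So $U=\Xi_*C\,\Psi(z-\xi)^{-1}$ is entire in $z$, bounded in $\C_+$, and in $SU(2)$ for real $z$. By Liouville's theorem, $U$ depends only on $\xi$.

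Now compare the equation for $\Xi_*$ with \eqref{model}. The coefficient of $z$ shows that $U$ is diagonal. The diagonal part then shows that $U$ is constant. The off-diagonal part gives $i\kappa A_*=U_{11}^2\beta$. So $A_*$ is a constant of modulus $\alpha(\kappa)$, which proves \eqref{claim}.

In particular $\liminf\mathcal E_t\ge\alpha^2$ almost everywhere. By part (ii), the measures $4t(1-w(4\kappa t,t))\dd\kappa$ converge weakly to $\mu$, without loss of mass. So do their averages $\mathcal E_t\dd\kappa$. Since $K$ is closed and $\mu_s(K)=0$,
\begin{equation}\label{port}
\limsup\int_K\mathcal E_t\le\int_K\alpha^2,\qquad\limsup\int_K2t|u(4\kappa t,t)|^2\dd\kappa\le\int_K\alpha^2 .
\end{equation}
Hence $\mathcal E_t\to\alpha^2$ in $L^1(K)$. Every sequence of times has a subsequence along which this convergence holds almost everywhere, and along it \eqref{claim} applies. By the generalized dominated convergence theorem,
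\[
\int_K\int_0^1\big(|A_t|-\alpha(\kappa)\big)^2\dd\xi\dd\kappa\le\int_K\Big(\mathcal E_t-2\alpha\Big|\int_0^1A_t\dd\xi\Big|+\alpha^2\Big)\dd\kappa\to0 .
\]
Substitute $\kappa+\xi/\sqrt{8t}$ for $\kappa$, and use the continuity of translations in $L^2$. This gives
\[
\int_\R\big(\sqrt{2t}|u(4\kappa t,t)|-\alpha(\kappa)\big)^2\chi_t(\kappa)\dd\kappa\to0,\qquad\chi_t(\kappa)=\int_0^1\mathbf 1_K\Big(\kappa-\frac\xi{\sqrt{8t}}\Big)\dd\xi .
\]
Since $\chi_t\to1$ almost everywhere on $K$, we have $\sqrt{2t}|u(4\kappa t,t)|\to\alpha$ locally in measure on $K$. The second bound in \eqref{port} turns this into convergence in $L^2(K)$.
\end{proof}

\subsection{The $\bar\partial$ transformation for Schwartz data}

We now prove Theorem \ref{schw}. We use the following classical facts about Schwartz data. They follow from the gauge transformation to the Zakharov-Shabat system; see \cite{ZT,FT}. The matrix $N(x,t,\cdot)$ is smooth on $\overline{\C_+}$, its columns do not vanish, and $N(x,t,0)=I$. The coefficient $b$ is a Schwartz function. There is a unitary matrix $N_\infty(x,t)$ such that
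\[
S=N_\infty\sigma_3N_\infty^{-1},\qquad\partial_k^j(N-N_\infty)=O(|k|^{-1-j}),\quad j=0,1,2,
\]
as $k\to\infty$ in $\overline{\C_+}$.

Enlarging $K$ slightly, we may assume that $k_0\ne0$. All estimates will be uniform, and the case $k_0=0$ then follows by continuity. Choose $\epsilon$ so small that $|a|\ge c>0$ in the sector $|\re k-k_0|\le2\epsilon|k-k_0|$ of $\overline{\C_+}$, for all $k_0\in K$. From now on $\chi$ means $\chi(k-k_0)$.

The function $\delta$ of Theorem \ref{schw} is $a_{(-\infty,k_0)}$, so $|a|\le|\delta|\le1$. On $\overline{\C_+}\cap\{\re k>k_0\}$, $\delta$ is analytic and nonzero, and it is unimodular on the real part of this set. The same holds for $a/\delta$ on the left. Near $K$ the measure $\mu_c$ has the smooth density $\nu/s^2$, and no zeros of $a$ have their real parts there. Thus $|\delta_0|=1$ and
\begin{equation}\label{delta}
\delta(k)=\delta_0(k-k_0)^{i\nu}\big(1+O(|k-k_0|\,|\log|k-k_0||)\big),\qquad k\to k_0 .
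\end{equation}

\medskip
\noindent\emph{Step 1: extension of the reflection coefficient.} We choose extensions that remove all the zeros of $a$ at once. In $\overline{\C_+}$ put
\[
b_+=\frac{f_0^\dagger g_0}{|f_0|^2},\quad b_-=\frac{g_0^\dagger f_0}{|g_0|^2},\quad
h_+=\frac{\overline{\det(f_0,f_0')}}{|f_0|^4},\quad h_-=-\frac{\overline{\det(g_0,g_0')}}{|g_0|^4},\quad
R_\pm=\frac{b_\pm}a+2i\eta h_\pm .
\]
Direct differentiation gives $\bar\partial b_\pm=ah_\pm$. Hence, away from the zeros of $a$,
\begin{equation}\label{dR}
\bar\partial R_\pm=2i\eta\,\bar\partial h_\pm=O\big(\eta(1+|k|)^{-3}\big).
\end{equation}
On $\R$ we have $R_+=r$ and $a^2R_-=\bar r/(1+|r|^2)$, and at infinity $R_\pm=O(1/k)$. The vector $(g_0-b_+f_0)/a$ is orthogonal to $f_0$, and its determinant with $f_0$ is $1$. So it is smooth on $\overline{\C_+}$, including at the zeros of $a$. The same is true of $(f_0-b_-g_0)/a$. Define
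\[
M=\begin{cases}\Big(\dfrac f\delta,\ \dfrac{\delta g}a-\chi\delta R_+e^{-2i\theta}f\Big),&\re k\ge k_0,\\[8pt]
\Big(\dfrac f\delta-\dfrac{\chi aR_-}\delta e^{2i\theta}g,\ \dfrac{\delta g}a\Big),&\re k\le k_0 .\end{cases}
\]
Where $\chi=1$, the modified columns are $\delta e^{-i\theta}T(g_0/a-R_+f_0)$ and $(a/\delta)e^{i\theta}T(f_0/a-R_-g_0)$. Therefore $M$ is smooth and bounded on $\overline{\C_+}\setminus\{k_0\}$. It lies in $SU(2)$ on $\R$, and $M(0)=I$. At infinity it tends to a matrix in $SU(2)$ of the form $N_\infty$ times a diagonal matrix. If $(p,q)$ is the first row of this limit, then
\begin{equation}\label{rec}
u=-2pq .
\end{equation}
We have $\bar\partial M=MW$. The only nonzero entry of $W$ is
\[
W_{12}=-\delta^2e^{-2i\theta}\bar\partial(\chi R_+)\ \text{ on the right},\qquad
W_{21}=-(a/\delta)^2e^{2i\theta}\bar\partial(\chi R_-)\ \text{ on the left},
\]
where $\bar\partial R_\pm$ is given by \eqref{dR}.

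Take $\rho=r(k_0)\delta_0^2(8t)^{-i\nu}$ in the model, and put $M^0=e^{-i\theta_0\sigma_3}P\big(\sqrt{8t}(k-k_0)\big)e^{i\theta_0\sigma_3}$. Then $\bar\partial M^0=M^0W^0$, with
\[
W^0_{12}=-r(k_0)\delta_0^2(k-k_0)^{2i\nu}e^{-2i\theta}\bar\partial\chi,\qquad
W^0_{21}=-\frac{\overline{r(k_0)}\,\delta_0^{-2}(k-k_0)^{-2i\nu}}{1+|r(k_0)|^2}e^{2i\theta}\bar\partial\chi
\]
on the right and on the left respectively. Extend $M,M^0,W,W^0$ to the lower half-plane by $F(\bar k)=\sigma_2\overline{F(k)}\sigma_2$. Since $M$ and $M^0$ lie in $SU(2)$ on $\R$, they are continuous across $\R\setminus\{k_0\}$.

\medskip
\noindent\emph{Step 2: the error equation.} To obtain uniformity near $k_0=0$ we use a conjugation familiar from the derivative NLS equation \cite{PS}. Write
\[
F^{[k]}=\begin{pmatrix}F_{11}&F_{12}/k\\kF_{21}&F_{22}\end{pmatrix}.
\]
Let $m$ be the first row of $M^{[k]}$, and let $Q=(M^0)^{[k_0]}$. The row $m$ is bounded, because $M$ is Lipschitz near $0$ and $M(0)=I$. The matrices $Q$ and $Q^{-1}$ are bounded uniformly in $k_0$ and $t$, because $\beta=O(k_0)$. The bounded row $E=mQ^{-1}$ tends to $(p,0)$ at infinity and satisfies, in the sense of distributions,
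\[
\bar\partial E=E\mathcal W,\qquad\mathcal W=Q\big(W^{[k]}-(W^0)^{[k_0]}\big)Q^{-1}.
\]

Write $k=s+i\eta$, and let $R$ be either $R_+$ or $a^2R_-$. Near $K$ the function $R$ is smooth, $\bar\partial R=0$ on $\R$, and $R(s)=s\hat R(s)$ with $\hat R$ smooth. Taylor's formula gives
\[
R(k)=k\hat R(s)+i\eta s\hat R'(s)+O(\eta^2).
\]
Hence $k^{\pm1}R(k)=k_0^{\pm1}R(k_0)+O(|k-k_0|)$ near $k_0$, uniformly in $k_0$. Moreover $|\bar\partial\chi|\lesssim1/|k-k_0|$, and on the support of $\bar\partial\chi$ the exponential factors are at most $e^{-ct|k-k_0|^2}$. Combining these facts with \eqref{delta} and \eqref{dR}, we find that $\mathcal W$ is supported in $|s-k_0|\ge\epsilon|k-k_0|$, and that there
\begin{equation}\label{Wb}
|\mathcal W|\lesssim\frac{e^{-8t|s-k_0||\eta|}}{1+|k|}+\Big(1+\log^+\frac1{|k-k_0|}\Big)e^{-ct|k-k_0|^2}.
\end{equation}

It follows that, for $t\ge2$,
\begin{equation}\label{West}
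\iint|\mathcal W|\lesssim\frac{\log t}t,\qquad\sup_{k'}\iint\frac{|\mathcal W(k)|}{|k-k'|}\lesssim\frac{\log t}{\sqrt t},\qquad\iint\frac{|\mathcal W(k)|}{|k|}\lesssim\varepsilon:=\frac{\log t}{\sqrt t+|x|}.
\end{equation}
We verify these in turn. The first term of \eqref{Wb} has integral at most
\[
C\int_0^\infty\min\Big(s,\frac1{ts}\Big)\frac{\dd s}{1+s}\lesssim\frac{\log t}t ,
\]
and the second term is integrated in polar coordinates. For the second bound, apply
\[
\iint\frac{|F(k)|}{|k-k'|}\lesssim\|F\|_{L^\infty}^{1/2}\|F\|_{L^1}^{1/2}
\]
to the first term. The second term is radially decreasing, so its potential is largest at $k'=k_0$. The third bound follows from the second if $|k_0|\le t^{-1/2}$. Otherwise, the region $|k|\ge|k_0|/2$ contributes $O(\log t/(t|k_0|))$, by the first bound. In $|k|<|k_0|/2$ the two terms contribute at most
\[
C\iint_{|k|<|k_0|/2}\frac{e^{-4t|k_0||\eta|}}{|k|}\lesssim\frac{\log(2+tk_0^2)}{t|k_0|}\qquad\text{and}\qquad C|k_0|e^{-ctk_0^2/4}\log t\lesssim\frac{\log t}{t|k_0|}.
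\]

By the Cauchy-Pompeiu formula and Liouville's theorem,
\[
E(k')=(p,0)+\frac1\pi\iint\frac{E(k)\mathcal W(k)}{k'-k}.
\]
Since $|p|\le1$ and $E$ is bounded, \eqref{West} gives $\sup|E|\le2$ for large $t$. It then gives
\begin{equation}\label{Eest}
E(0)=(p,0)+O(\varepsilon),\qquad\lim_{y\to+\infty}(k_0+iy)E_2(k_0+iy)=O\Big(\frac{\log t}t\Big).
\end{equation}
The limit exists because the support of $\mathcal W$ avoids a sector around the vertical line.

\medskip
\noindent\emph{Step 3: reconstruction.} The point $k=0$ corresponds to $z=-x/\sqrt{2t}$, and $\nu\lesssim k_0^2=z^2/8t$. So both errors in \eqref{Psmall} are $O(1/t)$, which is $O(\varepsilon)$. Since $m=EQ$ and $m_1(0)=1$, we obtain from \eqref{Eest}
\begin{equation}\label{m0}
p=1+O(\varepsilon),\qquad m_2(0)=\frac\beta{k_0\sqrt{2t}}\int_x^{\sgn(x)\infty}e^{-iy^2/4t}\dd y+O(\varepsilon).
\end{equation}
At infinity, $km_2\to q$. By \eqref{Pinf} and \eqref{Eest},
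\[
q=p\,\frac{i\beta e^{-2i\theta_0}}{k_0\sqrt{8t}}+O\Big(\frac{\log t}t\Big).
\]
By \eqref{beta}, $\beta/(i\sqrt2\,k_0)=\mathcal A$. Substituting into \eqref{rec} proves \eqref{uas}.

It remains to identify $m_2(0)$. For real $k\to0$, \eqref{ode} gives
\[
g_1=ik\int_x^\infty u\dd y+O(k^2),\qquad be^{-2i\theta}=f^\dagger g=ik\int_\R u\dd y+O(k^2).
\]
Near $k=0$ we have $M_{12}=\delta g_1/a$ if $x>0$, and $M_{12}=\delta(g_1-be^{-2i\theta}f_1)/a$ if $x<0$. In both cases
\[
m_2(0)=i\int_x^{\sgn(x)\infty}u\dd y .
\]
Together with \eqref{m0}, this proves \eqref{pas} and completes the proof of Theorem \ref{schw}.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{Hasimoto} Hasimoto, H. (1972) A soliton on a vortex filament. {\sl J. Fluid Mech.} {\bf 51}, 477-485.
\bibitem{BV} Banica, V., Vega, L. (2020) Evolution of polygonal lines by the binormal flow. {\sl Ann. PDE} {\bf 6}, Paper No. 6.
\bibitem{Takhtajan} Takhtajan, L. A. (1977) Integration of the continuous Heisenberg spin chain through the inverse scattering method. {\sl Phys. Lett. A} {\bf 64}, 235-237.
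\bibitem{ZT} Zakharov, V. E., Takhtajan, L. A. (1979) Equivalence of the nonlinear Schr\"odinger equation and the equation of a Heisenberg ferromagnet. {\sl Theor. Math. Phys.} {\bf 38}, 17-23.
\bibitem{FT} Faddeev, L. D., Takhtajan, L. A. (1987) Hamiltonian Methods in the Theory of Solitons, Springer, Berlin.
\bibitem{ZM} Zakharov, V. E., Manakov, S. V. (1976) Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method. {\sl Sov. Phys. JETP} {\bf 44}, 106-112.
\bibitem{Its} Its, A. R. (1981) Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations. {\sl Sov. Math. Dokl.} {\bf 24}, 452-456.
\bibitem{DZ} Deift, P., Zhou, X. (1993) A steepest descent method for oscillatory Riemann-Hilbert problems. Asymptotics for the MKdV equation. {\sl Ann. Math.} {\bf 137}, 295-368.
\bibitem{MM} McLaughlin, K. T.-R., Miller, P. D. (2006) The $\bar\partial$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights. {\sl Int. Math. Res. Pap.} {\bf 2006}, 48673.
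\bibitem{DM} Dieng, M., McLaughlin, K. T.-R. (2008) Long-time asymptotics for the NLS equation via dbar methods. arXiv:0805.2807.
\bibitem{BJM} Borghese, M., Jenkins, R., McLaughlin, K. T.-R. (2018) Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation. {\sl Ann. Inst. H. Poincar\'e C} {\bf 35}, 887-920.
\bibitem{Zhou} Zhou, X. (1989) Direct and inverse scattering transforms with arbitrary spectral singularities. {\sl Commun. Pure Appl. Math.} {\bf 42}, 895-938.
\bibitem{BLM} Bilman, D., Ling, L., Miller, P. D. (2020) Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy. {\sl Duke Math. J.} {\bf 169}, 671-760.
\bibitem{Li} Li, Z. (2021) On long time dynamics of 1D Schr\"odinger map flows. arXiv:2111.03999.
\bibitem{DIP} Desiraju, H., Its, A. R., Prokhorov, A. (2024) Nonlinear steepest descent on a torus: a case study of the Landau-Lifshitz equation. arXiv:2405.17662.
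\bibitem{ZGX} Zhou, X., Geng, X., Xue, B. (2026) Asymptotic behavior analysis of solutions to the Heisenberg ferromagnet equation with the Schwartz initial data. arXiv:2609.37573.
\bibitem{GGM} Gassot, L., G\'erard, P., Miller, P. D. (2026) A proof of the soliton resolution conjecture for the Benjamin-Ono equation. arXiv:2601.10488.
\bibitem{GL} G\'erard, P., Lenzmann, E. (2026) The half-wave maps equation on the real line: global well-posedness in energy space and soliton resolution. arXiv:2612.31120.
\bibitem{BM} Bilman, D., Miller, P. D. (2019) A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation. {\sl Commun. Pure Appl. Math.} {\bf 72}, 1722-1805.
\bibitem{Potapov} Potapov, V. P. (1955) The multiplicative structure of $J$-contractive matrix functions. {\sl Trudy Moskov. Mat. Obshch.} {\bf 4}, 125-236.
\bibitem{Remling} Remling, C. (2011) The absolutely continuous spectrum of Jacobi matrices. {\sl Ann. Math.} {\bf 174}, 125-171.
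\bibitem{ZS} Zakharov, V. E., Shabat, A. B. (1979) Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II. {\sl Funct. Anal. Appl.} {\bf 13}, 166-174.
\bibitem{dB} de Branges, L. (1968) Hilbert Spaces of Entire Functions, Prentice-Hall, Englewood Cliffs.
\bibitem{AC} Ahern, P. R., Clark, D. N. (1974) On inner functions with $H^p$-derivative. {\sl Michigan Math. J.} {\bf 21}, 115-127.
\bibitem{BLPT} Bor, G., Levi, M., Perline, R., Tabachnikov, S. (2020) Tire tracks and integrable curve evolution. {\sl Int. Math. Res. Not.} {\bf 2020}, 2698-2768.
\bibitem{ZGT} Zhou, Y., Guo, B., Tan, S. (1991) Existence and uniqueness of smooth solution for system of ferro-magnetic chain. {\sl Sci. China Ser. A} {\bf 34}, 257-266.
\bibitem{CSU} Chang, N.-H., Shatah, J., Uhlenbeck, K. (2000) Schr\"odinger maps. {\sl Commun. Pure Appl. Math.} {\bf 53}, 590-602.
\bibitem{WW} Whittaker, E. T., Watson, G. N. (1927) A Course of Modern Analysis, Cambridge University Press, Cambridge.
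\bibitem{PS} Pelinovsky, D. E., Shimabukuro, Y. (2018) Existence of global solutions to the derivative NLS equation with the inverse scattering transform method. {\sl Int. Math. Res. Not.} {\bf 2018}, 5663-5728.
\end{thebibliography}
\end{document}
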